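\documentclass[reqno, 12pt]{amsart}

\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Halving heights and torsion in class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Repeated extraction of square roots is used to bound the $n$-torsion in the class groups of quadratic fields. On average over a family of discriminants of positive density, a power saving of order $n^{-1/2}$ is obtained over the trivial bound, in place of the savings of order $1/n$ in the literature. A saving of $n^{-0.6}$ is shown to hold for a proportion of all quadratic fields that tends to $1$ as $n\to\infty$. There is also an application to the resultant equation studied by Browning and Chan.
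\end{abstract}

\subjclass[2020]{11R29 (11D09, 11G50, 11N25, 11R11)}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a real or imaginary quadratic field of discriminant $D_K$, and let $h_n(K)$ be the number of ideal classes of $K$ whose order divides $n$. The class number formula gives
\begin{equation}\label{eq:trivial}
h_n(K)\ll |D_K|^{\frac12}\log |D_K|,
\end{equation}
whereas the Cohen--Lenstra heuristics \cite{CL} predict that $h_n(K)$ is bounded on average when $n$ is odd. This paper asks how much of the exponent $\frac12$ can be removed when $n$ is large. Writing $P(D)$ for the largest prime factor of $D$, we shall study the sum
$$
S_n(X;\theta)=\sum_{\substack{K/\QQ\text{ quadratic}\\ |D_K|\leq X,\ P(D_K)\leq X^\theta}} h_n(K),
$$
as $X\to\infty$. The unrestricted sum is $S_n(X;1)$. For any fixed $\theta>0$, a positive proportion of all quadratic fields take part in the sum, by work of Ivi\'c and Tenenbaum \cite{IT} on squarefree friable integers.

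Our first result saves a power of $X$ whose exponent has order $1/\sqrt n$.

\begin{theorem}\label{t:friable}
Let $n\geq 2$ and let $\theta=1/\log_2(2n)$. Then
$$
S_n(X;\theta)\ll_n X^{\frac32-\frac{1}{9\sqrt n}}.
$$
\end{theorem}

Here $\log_2$ is the logarithm to base $2$. It follows that a positive proportion of quadratic fields satisfy $h_n(K)\leq |D_K|^{1/2-1/(10\sqrt n)}$. With a somewhat smaller saving we can reach nearly all of them. Put
$$
\kappa=\frac1{1+\log 2}=0.5906\dots.
$$

\begin{theorem}\label{t:typical}
Let $0<\ve\leq 1$ and let $n$ be sufficiently large in terms of $\ve$. Then
$$
h_n(K)\leq |D_K|^{\frac12-n^{-\kappa-\ve}}
$$
for all quadratic fields $K$ outside a set of upper density at most $n^{-\ve^2/40}$, the fields being ordered by $|D_K|$.
\end{theorem}

When $n$ is a large prime, all the published savings that we know of have order $1/n$. Ellenberg and Venkatesh \cite{EV} proved that $h_n(K)\ll |D_K|^{1/2-1/(2n)+\ve}$ under the generalised Riemann hypothesis. Heath-Brown \cite{HB} examined how far that hypothesis can be avoided for friable discriminants, and the bound is now unconditional as a consequence of the quasi-Riemann hypothesis; see Frei, Sofos and Widmer \cite{FSW}. On average, Koymans and Thorner \cite{KT} have shown that $S_n(X;1)\ll X^{3/2-1/(n+1)+\ve}$ for every $n$. For primes $n\geq 5$ one has
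\begin{equation}\label{eq:HBP}
S_n(X;1)\ll X^{\frac32-\frac{3}{2n+2}+\ve},
\end{equation}
by work of Heath-Brown and Pierce \cite{HBP} for imaginary fields, building on Soundararajan \cite{Sound}, and of Chan and Koymans \cite{CK} for real fields. A more flexible form of Theorem \ref{t:friable} is recorded in Lemma \ref{lem:friable}. For small $\theta$, its exponent is better than the one in \eqref{eq:HBP} as soon as $n\geq 37$. Our proofs need no information about the zeros of $L$-functions.

Landesman \cite{Land} has shown that a primitive binary quadratic form is $n$-torsion in the class group precisely when it has resultant $\pm1$ with a form of degree $n$. Browning and Chan \cite[Thm.~1.5]{BC} used this to prove that $N_n^-(B)\ll B^{3-2/(n+1)+\ve}$, where
$$
N_n^-(B)=\#\left\{(a,b,c)\in\ZZ^3:
\begin{array}{l}
|a|,|b|,|c|\leq B,\ b^2<4ac\\
\Res(R,ax^2+bx+c)=\pm1\\
\text{for some $R\in\ZZ[x]$ of degree $n$}
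\end{array}\right\}.
$$
Let $N_n^-(B;\theta)$ be the number of these triples for which $P(b^2-4ac)\leq B^\theta$.

\begin{corollary}\label{cor:res}
Let $n\geq 3$ and let $\theta=1/\log_2(2n)$. Then
$$
N_n^-(B;\theta)\ll_n B^{3-\frac{2}{9\sqrt n}}.
$$
\end{corollary}

All of these results come from an estimate for generalised Pell equations. Let $m_K$ be the odd part of $|D_K|$. Given an integer $k\geq 0$ and $\beta,\gamma>0$, let $\cK(X;k,\beta,\gamma)$ be the set of quadratic fields with $|D_K|\leq X$ for which there is a factorisation into positive integers
\begin{equation}\label{eq:fact}
m_K=a_1\cdots a_kq,\qquad a_j\geq X^{2^{j-1}\beta}\quad (1\leq j\leq k),\qquad q\geq X^\gamma.
\end{equation}
The following result is proved in Section \ref{s:iterate}.

\begin{theorem}\label{t:pell}
Let $k\geq 0$ and $A,\beta,\gamma,\ve>0$, with $\gamma>2^{1-k}A$, and let $N$ be a non-zero integer. Then there are $O(X^{1-\beta+\ve})$ fields $K\in\cK(X;k,\beta,\gamma)$, with $\gcd(m_K,N)=1$, that contain an algebraic integer $\alpha\notin\ZZ$ such that
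$$
\alpha\bar\alpha=N,\qquad |\alpha|,|\bar\alpha|\leq X^A.
$$
Here $\bar\alpha$ is the Galois conjugate of $\alpha$, and the implied constant is independent of $N$.
\end{theorem}

For sufficiently friable discriminants one can take $2^k$ to have order $A$ and $\beta$ to have order $1/A$. The closest earlier result is due to Diao \cite{Diao}. Using the determinant method, he shows that $t^2-Dy^2=1$ has fundamental solution at most $D^A$ for only $O(X^{1-c/A^2})$ non-square $D<X$, where $A\geq 3$ and $c>0$ is absolute. His theorem requires no factorisation of $D$.

Our argument is of a different kind. The number $u=\alpha/\bar\alpha$ is congruent to $1$ modulo every prime ideal dividing $m_K$, and so its height cannot be small. This is the fact behind the saving $1/(2n)$. Given two such numbers $u,u'$, belonging to discriminants $ar$ and $a'r$, we shall see that $\sqrt{uu'}$ often satisfies the same congruence at the primes dividing $r$, while having only half the height. The construction can be repeated once for each factor in \eqref{eq:fact}.

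Several of the ingredients have a history. Square roots of products of quadratic units are a classical feature of multiquadratic fields, as in Kubota \cite{Kubota}. The scarcity of $2$-extensions with given ramification is the phenomenon that underlies the bounds of Kl\"uners and Wang \cite{KW}. The repeated use of Cauchy's inequality follows the box theorem of Erd\H{o}s \cite{Erdos}. The passage from torsion to norm equations in Section \ref{s:rel} is that of \cite{EV, HBP, Sound}.

The method does need $D_K$ to have several large factors. It says nothing new about prime discriminants, and so it does not improve \eqref{eq:HBP} for the unrestricted sum. Nor does it settle the conjecture of Landesman stated in \cite[Conj.~1.2]{BC}.

\section{Square roots}\label{s:roots}

All number fields are taken inside a fixed algebraic closure of $\QQ$. For a place $v$ of a number field $L$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value on $\QQ$, and put $n_v=[L_v:\QQ_v]/[L:\QQ]$. The weights $n_v$ above a given place of $\QQ$ sum to $1$. By the product formula, the logarithmic Weil height of $u\in L^*$ is
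\begin{equation}\label{eq:height}
\mathrm{h}(u)=\sum_v n_v\log\max\{1,|u|_v\}=\frac12\sum_v n_v\bigl|\log|u|_v\bigr|.
\end{equation}
It does not depend on $L$, and it takes the same value at $u$, at $1/u$, and at the conjugates of $u$. Moreover $\mathrm{h}(u-1)\leq \mathrm{h}(u)+\log 2$.

For an even positive integer $w$, let $\Omega_w$ be the compositum of all Galois extensions of $\QQ$ of $2$-power degree that are unramified at every finite prime not dividing $w$. By a \emph{base} we shall mean a pair $(w,F)$, where $F\subset\Omega_w$ is a number field. Its \emph{degree} is $[F:\QQ]$.

\begin{lemma}\label{lem:fields}
The field $\Omega_w$ has $O_{d,\ve}(w^\ve)$ subfields of degree at most $d$, for any $\ve>0$. Furthermore, if $(w,F)$ is a base and $b\in F^*$ has even valuation at every prime ideal not dividing $w$, then $(w,F(\sqrt b))$ is a base.
\end{lemma}

\begin{proof}
Let $\omega(w)$ be the number of primes dividing $w$. The group $\Gamma=\Gal(\Omega_w/\QQ)$ is a pro-$2$ group, and the largest multiquadratic subfield of $\Omega_w$ is generated by $\sqrt{-1}$ and the $\sqrt p$ with $p\mid w$. By Burnside's basis theorem, $\Gamma$ is topologically generated by $\omega(w)+1$ elements. An open subgroup of index $e$ is the stabiliser of $1$ under a continuous homomorphism $\Gamma\to S_e$. Hence there are at most $(e!)^{\omega(w)+1}\ll_{e,\ve}w^\ve$ subfields of degree $e$.

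Since $w$ is even, the hypothesis on $b$ implies that $F(\sqrt b)$ is unramified away from $w$. The same is then true of its Galois closure. The latter is obtained from the Galois closure of $F$ by adjoining the square roots of the conjugates of $b$, and so its degree is a power of $2$.
\end{proof}

Let $(w,F)$ be a base and let $m>1$ be a squarefree integer coprime to $w$. A prime $p\mid m$ is odd and unramified in $F$. Thus $F(\sqrt m)/F$ is a quadratic extension, in which every prime ideal above $p$ ramifies. We write $u\mapsto\bar u$ for its non-trivial automorphism. An element $u\neq1$ of $F(\sqrt m)$ will be called \emph{admissible} for $m$ over $(w,F)$ if
\begin{enumerate}
\item[(i)] $u\bar u=1$;
\item[(ii)] $wu$ is an algebraic integer;
\item[(iii)] $|u-1|_V<1$ at every place $V$ of $F(\sqrt m)$ above a prime dividing $m$.
\end{enumerate}
It follows from (i) and (ii) that $w/u$ is also integral, so that $u$ is a unit away from $w$. It follows from (iii) that $u\neq -1$.

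\begin{lemma}\label{lem:lower}
If $u$ is admissible for $m$, over any base, then $\mathrm{h}(u)\geq\frac12\log(m/4)$.
\end{lemma}

\begin{proof}
A place $V$ above a prime $p\mid m$ has ramification index $2$ over $\QQ$, so that (iii) gives $|u-1|_V\leq p^{-1/2}$. Therefore
$$
\frac12\log m\leq \mathrm{h}\left(\frac1{u-1}\right)=\mathrm{h}(u-1)\leq \mathrm{h}(u)+\log2. \qedhere
$$
\end{proof}

The next result shows that an admissible element becomes a square after an extension of the base that involves no primes dividing $m$.

\begin{lemma}\label{lem:root}
Let $u$ be admissible for $m$ over $(w,F)$, and put
$$
b=2+u+\bar u,\qquad E=F(\sqrt b),\qquad \eta=\frac{1+u}{\sqrt b}.
$$
Then $(w,E)$ is a base, $\eta^2=u$, and $\eta$ has norm $1$ from $E(\sqrt m)$ to $E$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:b}
b=(1+u)(1+\bar u)=\frac{(1+u)^2}{u}\in F^*.
\end{equation}
Let $\fp\nmid w$ be a prime ideal of $F$, and let $\mathfrak P$ be a prime ideal of $F(\sqrt m)$ above it. If $\fp\mid m$ then $b\equiv4\bmod\mathfrak P$, whence $\ord_\fp b=0$. If $\fp\nmid m$ then $\fp$ is unramified in $F(\sqrt m)$, and \eqref{eq:b} gives $\ord_\fp b=2\ord_{\mathfrak P}(1+u)$. Thus $(w,E)$ is a base, by Lemma \ref{lem:fields}. In particular $E(\sqrt m)/E$ is quadratic, and its non-trivial automorphism sends $u$ to $\bar u$. The remaining claims now follow from \eqref{eq:b}.
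\end{proof}

We attach two pieces of data to an admissible element. First, let $\fp\mid m$ be a prime ideal of $E$. There is a unique prime ideal of $E(\sqrt m)$ above $\fp$, and $\eta^2\equiv1$ modulo this prime. Hence $\eta$ is congruent to exactly one of $\pm1$, which we call the \emph{sign} of $\eta$ at $\fp$.

Second, for a place $v$ of $F$ we put
$$
\lambda_v(u)=\bigl|\log|u|_V\bigr|,
$$
where $V$ is a place of $F(\sqrt m)$ above $v$. This is independent of $V$, by (i), and \eqref{eq:height} becomes
\begin{equation}\label{eq:lambda}
2\,\mathrm{h}(u)=\sum_v n_v\lambda_v(u).
\end{equation}
The \emph{type} of $u$ consists of the field $E$, the numbers $\lambda_v(u)$ for finite $v$, and the integers $\lfloor\lambda_v(u)\rfloor$ for infinite $v$. Types make no reference to $m$, and there are very few of them.

\begin{lemma}\label{lem:types}
Fix a base $(w,F)$ of degree at most $d$, and let $H\geq0$. As $m$ varies, the admissible elements of height at most $H$ have $O_{d,\ve}(w^\ve(H+1)^d)$ types in all.
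\end{lemma}

\begin{proof}
There are $O_{d,\ve}(w^\ve)$ choices for $E$, by Lemma \ref{lem:fields}. Let $v$ lie above the prime $p$, with ramification index $e\leq d$. Then $\lambda_v(u)$ is an integer multiple of $(\log p)/(2e)$. It is at most $(\ord_pw)\log p$, since $wu$ and $w/u$ are integral. This leaves at most $2d\ord_pw+1\leq(\ord_pw+1)^{2d}$ values. The finite places therefore give at most $\tau(w)^{2d^2}$ choices, where $\tau$ is the divisor function. Finally, there are at most $d$ infinite places, and at each of them \eqref{eq:lambda} gives $\lambda_v(u)\leq2dH$.
\end{proof}

We come now to the main construction.

\begin{lemma}\label{lem:halve}
Let $(w,F)$ be a base. Let $a\neq a'$ and $r>1$ be positive integers such that $ar$ and $a'r$ are squarefree and coprime to $w$. Let $u$ and $u'$ be admissible for $ar$ and $a'r$, respectively. Assume that they have the same type, with field $E$, and that their square roots $\eta,\eta'$ have the same sign at every prime ideal of $E$ dividing $r$. Then $\eta\eta'$ is admissible for $r$ over the base
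$$
(w',F')=\bigl(waa',E(\sqrt a,\sqrt{a'})\bigr),
$$
and
$$
\mathrm{h}(\eta\eta')\leq\frac12\mathrm{h}(u)+\frac14.
$$
\end{lemma}

\begin{proof}
It is clear that $(w',F')$ is a base, that $r$ is coprime to $w'$, and that $\eta,\eta'\in F'(\sqrt r)$. The non-trivial automorphism of $F'(\sqrt r)/F'$ fixes $E$ and negates both $\sqrt{ar}$ and $\sqrt{a'r}$. By Lemma \ref{lem:root} it inverts both $\eta$ and $\eta'$, which gives (i). The identity $(w\eta\eta')^2=(wu)(wu')$ gives (ii). At a place above a prime dividing $r$, the numbers $\eta$ and $\eta'$ are congruent to the same sign, which gives (iii).

Some prime divides exactly one of $ar$ and $a'r$. It does not divide $w$, and so it ramifies in exactly one of $E(\sqrt{ar})$ and $E(\sqrt{a'r})$. These two quadratic extensions of $E$ are therefore distinct. Their compositum $L$ has an automorphism that fixes $\eta$ and inverts $\eta'$, so that
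\begin{equation}\label{eq:conj}
\text{$\eta\eta'$ and $\eta/\eta'$ are conjugate.}
\end{equation}
If $\eta\eta'$ were equal to $1$, then $\eta/\eta'$ would be too, and we would have $u=\eta^2=1$. Hence $\eta\eta'\neq1$, and $\eta\eta'$ is admissible.

Let $V$ be a place of $L$ above the place $v$ of $F$, and put $x=\log|\eta|_V$ and $y=\log|\eta'|_V$. Then $2|x|=\lambda_v(u)$ and $2|y|=\lambda_v(u')$, whence
$$
|x+y|+|x-y|=2\max\{|x|,|y|\}=\max\{\lambda_v(u),\lambda_v(u')\}.
$$
The right hand side equals $\lambda_v(u)$ if $v$ is finite, and is at most $\lambda_v(u)+1$ if $v$ is infinite. On summing over $V$ with the weights $n_V$, we deduce from \eqref{eq:height} and \eqref{eq:lambda} that
$$
2\,\mathrm{h}(\eta\eta')+2\,\mathrm{h}(\eta/\eta')\leq2\,\mathrm{h}(u)+1.
$$
The two heights on the left are equal, by \eqref{eq:conj}.
\end{proof}

\section{Pell's equation: a worked example}

This section illustrates Lemma \ref{lem:halve} over the base $(2,\QQ)$. It is not needed for the proofs. Let $ar$ and $a'r$ be distinct odd squarefree integers, with $r>1$, and suppose that
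$$
t^2-ary^2=1,\qquad t'^2-a'ry'^2=1
$$
in positive integers. Put $\eta=t+y\sqrt{ar}$ and $\eta'=t'+y'\sqrt{a'r}$. Then $u=\eta^2$ is admissible and has height $\log\eta$. Up to a constant, Lemma \ref{lem:lower} is just the obvious inequality $t>\sqrt{ar}$.

The sign of $\eta$ at a prime $p\mid r$ is the residue of $t$ modulo $p$. If $\eta$ and $\eta'$ have the same signs then $r\mid t-t'$. Since $t\neq t'$, we find that $\max\{t,t'\}>r$, which doubles the exponent of $r$. The same gain is visible in terms of heights, since
$$
\mathrm{h}(\eta\eta')=\frac12\log\max\{\eta,\eta'\},
$$
while the norm of $\eta\eta'-1$ from $\QQ(\sqrt{ar},\sqrt{a'r})$ to $\QQ$ is $4(t-t')^2$.

The second description has the advantage that it can be iterated. We regard $\eta\eta'$ as a solution of Pell's equation for $r$ over $\QQ(\sqrt a,\sqrt{a'})$. If $r=bq$, we may compare it with a solution for $b'q$ that has been built from the same pair $a,a'$. This involves the four integers
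$$
abq,\qquad a'bq,\qquad ab'q,\qquad a'b'q.
$$
Provided that types and signs match at both stages, the conclusion is that $t\gg q^2$. After $k$ stages one has used $2^k$ equations, and the conclusion is that $t\gg q^{2^{k-1}}$. It remains to show that any sufficiently dense set of solutions contains a matching configuration.

\section{Iterating the construction}\label{s:iterate}

Let $X\geq 11$, and let $1\leq A_1,\dots,A_k\leq X$ and $11\leq Q\leq X$. We put
$$
H_k=\frac12+2^{k-1}\log\frac Q{11},
$$
so that $\frac12H_k+\frac14=H_{k-1}$. Given a base $(w,F)$, let $T(w,F;A_1,\dots,A_k,Q)$ be the number of integer vectors $(a_1,\dots,a_k,q)$ with
$$
A_j\leq a_j<2A_j,\qquad Q\leq q<2Q,
$$
such that $m=a_1\cdots a_kq$ is squarefree and coprime to $w$, and such that some element of height at most $H_k$ is admissible for $m$ over $(w,F)$.

\begin{lemma}\label{lem:T}
Let $k\geq0$, let $C,d\geq1$ and let $\ve>0$. For any base $(w,F)$ of degree at most $d$, with $w\leq X^C$, we have
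$$
T(w,F;A_1,\dots,A_k,Q)\ll_{k,C,d,\ve}X^\ve A_1\cdots A_kQ\sum_{j=1}^kA_j^{-2^{1-j}}.
$$
\end{lemma}

\begin{proof}
We use induction on $k$, for all $C,d,\ve$ at once. Since $4e<11$, we have $H_0<\frac12\log(Q/4)$. Thus there is nothing to count when $k=0$, by Lemma \ref{lem:lower}.

Let $k\geq1$ and write $T$ for the quantity to be estimated. For each vector that it counts, choose an admissible element $u$ of height at most $H_k$, together with a square root $\eta$ as in Lemma \ref{lem:root}. By Lemma \ref{lem:types}, there is one type that is shared by $T_1$ of the vectors, where
\begin{equation}\label{eq:T1}
T\ll X^\ve T_1.
\end{equation}
We keep only these vectors, and we let $E$ be the field belonging to their type. Note that $[E:\QQ]\leq2d$.

Write $\mathbf r=(a_2,\dots,a_k,q)$ and $r=a_2\cdots a_kq$, and put $M=A_2\cdots A_kQ$. Let $s$ be an assignment of signs to the prime ideals of $E$ dividing $r$. For squarefree $r$ there are at most $\tau(r)^{2d}$ such assignments, and so there are $O(X^\ve M)$ pairs $(\mathbf r,s)$. Let $\nu(\mathbf r,s)$ be the number of $a$ for which $(a,\mathbf r)$ is one of our vectors and the corresponding $\eta$ has the signs $s$. Then $\sum\nu(\mathbf r,s)=T_1$, and Cauchy's inequality yields
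\begin{equation}\label{eq:cauchy}
T_1^2\ll X^\ve M\sum_{\mathbf r,s}\nu(\mathbf r,s)^2=X^\ve M\Biggl(T_1+\sum_{a\neq a'}U(a,a')\Biggr).
\end{equation}
Here $a,a'$ run over $[A_1,2A_1)$, and $U(a,a')$ is the number of $\mathbf r$ for which both $(a,\mathbf r)$ and $(a',\mathbf r)$ are among our vectors, with the same signs at the prime ideals dividing $r$.

Fix $a\neq a'$. For each $\mathbf r$ counted by $U(a,a')$, Lemma \ref{lem:halve} produces an element of height at most $H_{k-1}$ that is admissible for $r$ over the base
$$
(w',F')=\bigl(waa',E(\sqrt a,\sqrt{a'})\bigr).
$$
This base does not depend on $\mathbf r$. It has degree at most $8d$, and $w'\leq X^{C+3}$. The induction hypothesis therefore gives
$$
U(a,a')\leq T(w',F';A_2,\dots,A_k,Q)\ll X^\ve M\sum_{j=2}^kA_j^{-2^{2-j}},
$$
uniformly in $a$ and $a'$. There are $O(A_1^2)$ pairs $(a,a')$, and so \eqref{eq:cauchy} implies that
$$
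T_1\ll X^\ve M+X^\ve A_1M\sum_{j=2}^kA_j^{-2^{1-j}}=X^\ve A_1M\sum_{j=1}^kA_j^{-2^{1-j}}.
$$
We complete the induction by inserting this into \eqref{eq:T1} and replacing $\ve$ by $\ve/2$.
\end{proof}

We can now prove Theorem \ref{t:pell}. We may assume that $X$ is large, and that $|N|\leq X^{2A}$, since otherwise there are no fields to count. We work over the base
$$
w=2|N|,\qquad F=\QQ(\sqrt{-1},\sqrt2).
$$
Let $K$ and $\alpha$ be as in the theorem, and put $m=m_K$. Then $m>1$ is squarefree and coprime to $w$, and $K$ is one of the four fields $\QQ(\sqrt{\pm m})$, $\QQ(\sqrt{\pm2m})$. Hence $K\subset F(\sqrt m)$, and conjugation over $F$ restricts to conjugation on $K$.

We claim that $u=\alpha/\bar\alpha$ is admissible for $m$. We have $u\neq1$ because $\alpha\notin\ZZ$. Condition (i) is clear, and (ii) holds because $Nu=\alpha^2$. A prime ideal of $K$ dividing $m$ is ramified, and so $\alpha$ and $\bar\alpha$ have the same residue modulo it. This residue is non-zero, since $\gcd(m,N)=1$, and (iii) follows. Moreover, the product formula and the integrality of $\alpha$ give
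$$
\mathrm{h}(u)=\sum_vn_v\log\max\{|\alpha|_v,|\bar\alpha|_v\}\leq A\log X.
$$

The factorisations \eqref{eq:fact} are covered by $O((\log X)^{k+1})$ dyadic boxes with
$$
A_j\geq X^{2^{j-1}\beta},\qquad Q\geq X^\gamma,\qquad A_1\cdots A_kQ\leq X.
$$
Since $2^{k-1}\gamma>A$ and $X$ is large, we have $Q\geq11$ and $A\log X\leq H_k$ in every box. By Lemma \ref{lem:T}, each box contributes $O(X^{1-\beta+\ve/2})$ values of $m$. Each value of $m$ belongs to at most four fields, and Theorem \ref{t:pell} follows.

\section{Torsion in the class group}

\subsection{Short relations}\label{s:rel}

If $h_n(K)$ is large then few ideal classes are $n$-th powers, and the pigeonhole principle produces many elements of small norm. The following form of this observation is essentially due to Ellenberg and Venkatesh \cite{EV}.

\begin{lemma}\label{lem:pigeon}
Let $K$ be a quadratic field with $|D_K|\leq X$, and suppose that exactly $W$ primes in $(Z,2Z]$ split in $K$. There is a positive integer $G\ll X^{1/2}(\log X)/h_n(K)$ with the following property. For at least $W^2/G-W$ ordered pairs $(p,p')$ of distinct split primes in $(Z,2Z]$, the field $K$ contains an algebraic integer $\alpha\notin\ZZ$ such that
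$$
\alpha\bar\alpha=\pm(pp')^n,\qquad |\alpha|,|\bar\alpha|\leq2(2Z)^n.
$$
\end{lemma}

\begin{proof}
Let $h(K)$ be the class number. Exactly $h(K)/h_n(K)$ ideal classes are $n$-th powers, and we fix an ideal in each of them. For each of the split primes $p$, choose a prime ideal $\fp$ above it and write $\fp^n=\xi_p\mathfrak b$, where $\xi_p\in K^*$ and $\mathfrak b$ is one of the fixed ideals. Put $t_p=\log|\xi_p/\bar\xi_p|$. If $K$ is imaginary then $t_p=0$. If $K$ is real, with regulator $R_K$, we multiply $\xi_p$ by a unit so as to have $0\leq t_p<2R_K$.

Sort the primes according to $\mathfrak b$ and $\lfloor t_p\rfloor$, and let $G$ be the number of possible classes. In the real case $G\leq(2R_K+1)h(K)/h_n(K)$ and $R_K\gg1$. Thus the class number formula gives the stated bound for $G$ in both cases. By Cauchy's inequality, at least $W^2/G-W$ ordered pairs of distinct primes lie in a common class. For such a pair, put $\alpha=p'^n\xi_p/\xi_{p'}$. This generates the integral ideal $(\fp\bar\fp')^n$, which has norm $(pp')^n$ and is not fixed by conjugation. Finally, $|\log|\alpha/\bar\alpha||=|t_p-t_{p'}|<1$, so that $|\alpha|,|\bar\alpha|\leq e^{1/2}(pp')^{n/2}$.
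\end{proof}

On combining this with Theorem \ref{t:pell}, we obtain the estimate from which both of the main theorems will be deduced.

\begin{lemma}\label{lem:main}
Let $n\geq2$ and $k\geq0$. Let $0<\delta<\frac13$, let $\beta,\ve>0$, and let $\gamma>2^{1-k}n\delta$. Then
$$
\#\bigl\{K\in\cK(X;k,\beta,\gamma):h_n(K)\geq X^{\frac12-\delta}\bigr\}\ll X^{1-\delta}+X^{1+\delta-\beta+\ve},
$$
where the implied constant may depend on every parameter except $X$.
\end{lemma}

\begin{proof}
We may assume that $X$ is large, and that $\ve$ is small enough to ensure that
$$
3\delta+2\ve\leq1,\qquad \gamma>2^{1-k}A,\quad\text{where } A=n(\delta+2\ve).
$$
Put $Z=X^{\delta+\ve}$, so that $2(2Z)^n\leq X^A$. Let $W_0\asymp Z/\log Z$ be the number of primes in $(Z,2Z]$.

We first remove the fields in which few of these primes split. If $p\neq p'$, the Jacobi symbol $(\frac{D}{pp'})$ sums to zero over a period. Summing over all integers $D$, we therefore have
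$$
\sum_{|D|\leq X}\Biggl(\sum_{Z<p\leq2Z}\left(\frac Dp\right)\Biggr)^2\ll XW_0+Z^2W_0^2.
$$
Thus the inner sum exceeds $W_0/2$ in absolute value for only $O(X/W_0+Z^2)=O(X^{1-\delta})$ values of $D$. Each discriminant is divisible by $O(1)$ primes in $(Z,2Z]$, and so at least $W_0/5$ of the primes split in each of the other fields.

Suppose that $Y$ of the fields to be counted remain. For each of them we have $G\ll X^\delta\log X=o(W_0)$ in Lemma \ref{lem:pigeon}, and we obtain $\gg W_0^2X^{-\delta}/\log X$ pairs $(p,p')$. On the other hand, fix a pair $(p,p')$. Any field in which both primes split has $\gcd(m_K,pp')=1$. Applying Theorem \ref{t:pell} with $N=\pm(pp')^n$, we see that the pair arises from $O(X^{1-\beta+\ve/2})$ fields. Hence
$$
Y\,\frac{W_0^2}{X^\delta\log X}\ll W_0^2X^{1-\beta+\ve/2},
$$
which gives $Y\ll X^{1+\delta-\beta+\ve}$.
\end{proof}

\subsection{Friable discriminants}

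When all the prime factors of $D_K$ are small, the factorisation \eqref{eq:fact} can be found greedily.

\begin{lemma}\label{lem:friable}
Let $n\geq2$, $k\geq0$ and $\theta>0$, with $k\theta<1$. Then
$$
S_n(X;\theta)\ll_{n,k,\theta,\ve}X^{\frac32-\delta+\ve},\qquad\text{where }\delta=\frac{1-k\theta}{2^{1-k}n+2^{k+1}},
$$
for any $\ve>0$.
\end{lemma}

\begin{proof}
Note that $0<\delta\leq\frac14$. Put $\beta=2\delta$ and $\gamma=2^{1-k}n\delta+\delta$. The definition of $\delta$ says that
\begin{equation}\label{eq:budget}
\sum_{j=1}^k(2^{j-1}\beta+\theta)+\gamma=1-\delta.
\end{equation}
Suppose that $P(D_K)\leq X^\theta$ and $m_K\geq X^{1-\delta}$. For $j=1,\dots,k$ in turn, form $a_j$ by multiplying together unused prime factors of $m_K$ until the product first reaches $X^{2^{j-1}\beta}$. Then $a_j\leq X^{2^{j-1}\beta+\theta}$. It follows from \eqref{eq:budget} that the primes never run out, and that the remaining factor is at least $X^\gamma$. Thus $K\in\cK(X;k,\beta,\gamma)$.

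There are $O(X^{1-\delta})$ fields with $m_K<X^{1-\delta}$. Hence Lemma \ref{lem:main} shows that $h_n(K)<X^{1/2-\delta}$ for all but $O(X^{1-\delta+\ve/2})$ of the fields in $S_n(X;\theta)$. The lemma follows on applying \eqref{eq:trivial} to the exceptions.
\end{proof}

To deduce Theorem \ref{t:friable}, we take $\theta=1/\log_2(2n)$ and choose $k\geq0$ such that $\sqrt{n/2}\leq2^k<\sqrt{2n}$. Then $k\theta<\frac12$ and
$$
2^{1-k}n+2^{k+1}\leq2\sqrt n\left(\sqrt2+\frac1{\sqrt2}\right)=3\sqrt{2n}.
$$
Thus $\delta>1/(6\sqrt{2n})>1/(9\sqrt n)$, and it suffices to take $\ve$ small.

We turn to Corollary \ref{cor:res}. Let $K$ be an imaginary quadratic field. It is shown in the proof of \cite[Lemma~5.2]{BC} that $O(B^2h_n(K)/|D_K|)$ of the triples counted by $N_n^-(B)$ have $b^2-4ac$ equal to $D_K$ times a square. Only fields with $|D_K|\leq4B^2$ and $P(D_K)\leq B^\theta$ are relevant to $N_n^-(B;\theta)$. Those with $|D_K|\leq B$ contribute $O(B^{5/2}\log B)$, by \eqref{eq:trivial}. If $X\geq B$ then $B^\theta\leq X^\theta$, and so the fields with $X/2<|D_K|\leq X$ contribute
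$$
\ll\frac{B^2}XS_n(X;\theta)\ll B^2X^{\frac12-\frac1{9\sqrt n}}.
$$
The corollary follows on summing over dyadic $X\ll B^2$.

\subsection{Typical discriminants}

It remains to prove Theorem \ref{t:typical}. A typical integer of size $X$ has about $\log(1/\delta)$ prime factors exceeding $X^\delta$, and each of them allows us to halve the height once. The requirement that $2^k$ should exceed $n\delta$ then leads to the exponent $\kappa$. To make this precise, we put
\begin{equation}\label{eq:param}
\delta=n^{-\kappa-\ve},\qquad\beta=4\delta,\qquad k=\lceil\kappa\log n\rceil.
\end{equation}

\begin{lemma}\label{lem:anatomy}
Let $0<\ve\leq1$, let $n$ be large in terms of $\ve$, and let $X$ be large in terms of $n$ and $\ve$. Then all but $O(Xn^{-\ve^2/32}\log n)$ positive integers $m\leq X$ have distinct prime factors $a_1,\dots,a_k$ such that
$$
X^{2^{j-1}\beta}\leq a_j\leq X^{\frac1{2k}}\qquad(1\leq j\leq k).
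$$
The implied constant is absolute.
\end{lemma}

\begin{proof}
For $1\leq i\leq k$, let $\cP_i$ be the set of primes $p$ with $X^{\beta e^{k-i}}<p\leq X^{1/(2k)}$, and let $\omega_i(m)$ be the number of primes in $\cP_i$ that divide $m$. By Mertens' theorem and \eqref{eq:param},
$$
\sum_{p\in\cP_i}\frac1p=i-k+\log\frac1{2k\beta}+o(1)\geq i+\frac\ve2\log n.
$$
Any multiplicative function $f$ with values in $[0,1]$ satisfies
$$
\sum_{m\leq X}f(m)\ll X\exp\Biggl(\sum_{p\leq X}\frac{f(p)-1}p\Biggr),
$$
with an absolute implied constant, by \cite[Thm.~01]{HT} and Mertens' theorem. We apply this with $f(m)=e^{-s\omega_i(m)}$, where $s=\ve/4$. The number of $m\leq X$ with $\omega_i(m)<i$ is then at most
$$
e^{si}\sum_{m\leq X}f(m)\ll X\exp\left(si-(1-e^{-s})\left(i+\frac\ve2\log n\right)\right).
$$
Since $1-e^{-s}\geq s-s^2/2\geq s/2$ and $i\leq k\leq\log n$, the argument of the exponential is at most
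$$
\frac{s^2}2\log n-\frac{s\ve}4\log n=-\frac{\ve^2}{32}\log n.
$$
Outside an acceptable exceptional set, we therefore have $\omega_i(m)\geq i$ for every $i\leq k$.

For such an $m$, let $p_1>\dots>p_k$ be the $k$ largest prime factors not exceeding $X^{1/(2k)}$. Then $p_i\in\cP_i$, and $a_j=p_{k+1-j}$ satisfies $a_j>X^{\beta e^{j-1}}\geq X^{2^{j-1}\beta}$.
\end{proof}

Let $n$ be large and fixed, and let $X\to\infty$. The number of quadratic fields with $|D_K|\leq X$ has order $X$, and we may discard the $o(X)$ fields with $|D_K|<X^{1-\delta}$. Each value of $m_K$ belongs to at most four fields. Thus $m_K$ is exceptional in Lemma \ref{lem:anatomy} for a proportion $O(n^{-\ve^2/32}\log n)$ of the fields, which is at most $n^{-\ve^2/40}$.

For each of the remaining fields we have $m_K=a_1\cdots a_kq$, with $a_j$ as in Lemma \ref{lem:anatomy} and
$$
q\geq\frac{|D_K|}{8X^{1/2}}\geq X^{\frac13}.
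$$
Hence $K\in\cK(X;k,\beta,\frac13)$. If the bound in Theorem \ref{t:typical} fails for $K$, then
$$
h_n(K)>|D_K|^{\frac12-\delta}\geq X^{\frac12-2\delta}.
$$
Now $\kappa\log2=1-\kappa$, so that $2^k\geq n^{1-\kappa}$ and
$$
2^{1-k}n\cdot2\delta\leq4n^{-\ve}<\frac13.
$$
We may therefore apply Lemma \ref{lem:main} with $2\delta$ in place of $\delta$, and with $\delta$ in place of $\ve$. Since $\beta=4\delta$, it shows that there are $O(X^{1-\delta})=o(X)$ such fields. This completes the proof of Theorem \ref{t:typical}.

\end{document}
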